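\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\bi{\mathbf{i}}
\newcommand\one{\mathbf{1}}
\newcommand\D{\mathcal{D}}
\newcommand\h{\mathcal{H}}
\newcommand\A{\mathcal{A}}
\newcommand\X{\mathcal{X}}
\newcommand\Ser{\mathcal{S}}
\newcommand\sli{\mathcal{P}}
\newcommand\Hom{\on{Hom}}
\newcommand\Stab{\on{Stab}}
\newcommand\ToSS{\on{ToSS}}
\newcommand\gldim{\on{gldim}}
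\renewcommand\Re{\on{Re}}
\renewcommand\Im{\on{Im}}

\title[Contractibility and global dimension]
{Contractibility and global dimension of stability conditions on hereditary categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Qiu and Zhang proved that the stability conditions of global dimension at most $1$
on a Euclidean quiver form a contractible space. We treat the higher sublevel sets of the
global dimension function. For any hereditary abelian category whose Grothendieck group is a lattice
of finite rank, we construct a flow that retracts the stability space onto every closed sublevel set
of level greater than $2$. For length categories, and so for every acyclic quiver, all open and closed
sublevel sets of level at least $2$ are contractible. At level $1$ this fails for every wild quiver.
The levels strictly between $1$ and $2$ are left open.
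\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setlength\parindent{0pt}
\setlength{\parskip}{5pt}

%=========================================================
\section{Introduction}
%=========================================================
\subsection{Stability conditions and global dimension}

Bridgeland \cite{B} attached to a triangulated category $\D$ a complex manifold $\Stab\D$ of
stability conditions. It carries the continuous function $\gldim$ of Ikeda and Qiu \cite{IQ,Q1},
which measures how far a non-zero morphism between semi-stable objects can raise the phase.
This function filters $\Stab\D$ by the sublevel sets
\[
  \Stab_{<x}\D=\{\sigma\mid\gldim\sigma<x\},\qquad
  \Stab_{\le x}\D=\{\sigma\mid\gldim\sigma\le x\}.
\]
For an integer $N$, the condition $\gldim\sigma\le N$ says that $\Hom(\A,\A[k])=0$ for all $k>N$
and for the heart $\A$ of every rotation of $\sigma$.

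Let $\on{Gd}\D$ be the infimum of $\gldim$. Qiu \cite[Conj.~5.3]{Q2} conjectured that the
differential of $\gldim$ yields a flow under which
\begin{itemize}
\item[(C1)] $\Stab_{<x}\D$ contracts to $\Stab_{<y}\D$ whenever $\on{Gd}\D<y<x$;
\item[(C2)] $\Stab_{<x}\D$ contracts to the minimum locus of $\gldim$ whenever $\on{Gd}\D<x$,
provided that the infimum is attained.
\end{itemize}
We are concerned with these topological conclusions, and do not ask the flow to be a gradient flow.

\subsection{Beyond total semi-stability}

The set $\Stab_{\le1}\D$ is the space $\ToSS\D$ of total semi-stability conditions.
The main theorem of Qiu and Zhang \cite[Thm.~1.1]{QZ} describes it for a Euclidean quiver and
contracts it to a point. Their argument uses the semi-stability of all indecomposable objects and the
shape of the Auslander--Reiten quiver. Our main result deals with all levels from $2$ onwards
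and makes no assumption on the representation type.

\begin{theorem}\label{thm:0}
Let $\h$ be a hereditary abelian category with $K(\h)\cong\ZZ^n$, and let $\D=\D^b(\h)$.
\begin{enumerate}
\item The function $\gldim$ is finite, and there is a continuous semiflow $(\Phi_s)_{s\ge0}$ on
$\Stab\D$ such that
\begin{equation}\label{eq:main}
  \gldim\Phi_s(\sigma)-2\le e^{-s}\,(\gldim\sigma-2).
\end{equation}
\item For $2<y<x\le\infty$, the space $\Stab_{\le y}\D$ is a strong deformation retract of
$\Stab_{<x}\D$ and of $\Stab_{\le x}\D$, and the inclusion $\Stab_{<y}\D\subset\Stab_{<x}\D$
is a homotopy equivalence.
\item If $\h$ has finite length, there is a contraction of $\Stab\D$ to a point which preserves
$\Stab_{<x}\D$ and $\Stab_{\le x}\D$ for all $x\ge2$ at once.
In particular, all these spaces are contractible.
\end{enumerate}
\end{theorem}

Parts (1) and (2) apply, for instance, to weighted projective lines of any weight type.
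Part (3) applies to finite dimensional hereditary algebras over any field, and to nilpotent
representations of any finite quiver, with loops and oriented cycles allowed.

The idea is to construct a tangent vector at each $\sigma$ for which the phase $\phi$ of every
stable object in $\h[k]$ moves with velocity between $k-\phi$ and $k+1-\phi$.
We obtain it as a Fourier coefficient of a family of additive functions, one on each rotated heart
of $\sigma$. Non-zero morphisms raise $k$ by at most one, and this leads to \eqref{eq:main}.

Together with \cite{QZ} and a study of level $1$ in the wild case, the theorem settles all integer
levels for representation-infinite quivers.

\begin{corollary}\label{cor:0}
Let $Q$ be a connected acyclic non-Dynkin quiver, $\D=\D^b(\on{mod}\CC Q)$, and $N\ge1$ an integer.
Then $\Stab_{\le N}\D$ is contractible, unless $N=1$ and $Q$ is wild.
In that case it has infinitely many connected components.
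\end{corollary}

Thus, in all affine types, $\ToSS\D$ is homotopy equivalent to each $\Stab_{\le x}\D$ with
$2\le x\le\infty$, whereas (C2) is false for every wild quiver.

We neither prove nor disprove (C1) for $1<y<2$, and this range remains open in affine types D and E.
Our method cannot reach it in general: the constant $2$ in \eqref{eq:main} is optimal among
flows obeying the same speed bound as ours (Proposition~\ref{pp:sharp}).

The closest earlier results are the following.
\begin{itemize}
\item Qiu \cite{Q2} treats the levels $x\ge1$ for topological Fukaya categories, away from finitely
many critical values. This covers types $A_n$ and $\widetilde{A_{p,q}}$.
The projective plane is studied by way of $\gldim$ in \cite{FLLQ}.
\item Fan, Han, Qiu, Wu, Zhang and Zhang \cite{FHQWZZ} treat the levels $x<1$ for Dynkin quivers.
Their flow is built from the Auslander--Reiten translation and differs from ours.
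\item The whole space $\Stab\D$, which is the case $x=\infty$, was shown to be contractible for
Dynkin quivers in \cite{QW}, for $\widetilde{A_{p,q}}$ in \cite{HKK} and again in \cite{QZ},
and for wild Kronecker quivers in \cite{DK}. Its connectedness for acyclic quivers is proved in
\cite{OW}. The point of Theorem~\ref{thm:0} is the control of $\gldim$ during the contraction.
\end{itemize}
Two ingredients are borrowed. The study of an aisle through its intersections with the shifts of
$\h$ follows Stanley and van Roosmalen \cite{SvR}, and the last step of our contraction is a linear
interpolation of central charges, as in \cite{QZ}.

%=========================================================
\section{Preliminaries}
%=========================================================
All categories are essentially small. In this section $\D$ is a triangulated category with
$K=K(\D)\cong\ZZ^n$, and we put $K_\RR=K\otimes\RR$.

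\subsection{Stability conditions on triangulated categories}\

A stability condition $\sigma=(Z,\sli)$ consists of a central charge $Z\colon K\to\CC$ and a slicing
$\sli$, see \cite{B}. We write $\phi^+_\sigma(E)$ and $\phi^-_\sigma(E)$ for the largest and smallest
phase of a Harder--Narasimhan (HN) factor of $E\ne0$, and $\sli(I)$ for the category of objects whose
HN factors have phases in the interval $I$. The support property is always imposed. It says that
\[
  \|U\|_\sigma=\sup\left\{\frac{|U(E)|}{|Z(E)|}\ \middle|\ E\text{ is $\sigma$-semi-stable}\right\}
\]
is finite for every $U\in\Hom(K,\CC)$. Hence the semi-stable objects with bounded $|Z|$ have only
finitely many classes, $|Z|$ is bounded away from zero on semi-stable objects, and every semi-stable
object is an iterated extension of stable objects of the same phase, called its \emph{stable factors}.

The distance $d(\sli,\sli')$ between two slicings is the supremum of
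$|\phi^\pm_{\sli}(E)-\phi^\pm_{\sli'}(E)|$ over $E\neq0$. It is continuous on $\Stab\D$.
The map $\sigma\mapsto Z$ is a local homeomorphism from the Hausdorff space $\Stab\D$ to
$\Hom(K,\CC)$, in the following effective form.

\begin{theorem}[{\cite[Thm.~1.2, Lem.~6.4 and Thm.~7.1]{B}}]\label{thm:B}
Let $\sigma=(Z,\sli)\in\Stab\D$ and $0<\epsilon<1/8$. If $\|Z'-Z\|_\sigma<\sin\pi\epsilon$, there is a
unique $\sigma'=(Z',\sli')\in\Stab\D$ with $d(\sli,\sli')<\epsilon$. It depends continuously on $Z'$.
\end{theorem}

The bound $1/8$ works for every $\sigma$, since the support property makes $\sli(I)$ of finite length
for every interval $I$ of length less than one.

The \emph{global dimension} of $\sigma$ is
\[
  \gldim\sigma=\sup\{\phi_\sigma(B)-\phi_\sigma(A)\mid A,B\text{ semi-stable},\ \Hom(A,B)\ne0\}.
\]
It is continuous in $\sigma$ (\cite{IQ}), and it is at most $1$ exactly when all indecomposable objects
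are semi-stable (\cite[Prop.~3.5]{Q1}). We will often use the following consequence of the long
exact sequences.
\begin{itemize}
\item[$(*)$] If $\Hom(A,B)\ne0$, and $A$ and $B$ are iterated extensions of objects $A_i$ and $B_j$,
then $\Hom(A_i,B_j)\ne0$ for some $i,j$.
\end{itemize}
In particular, stable objects suffice in the definition of $\gldim$.

\subsection{Paths of stability conditions}\

By a \emph{path} we mean a continuous family $\sigma_s=(Z_s,\sli_s)$ such that $s\mapsto Z_s$ is $C^1$.
Its \emph{speed} is $\|\dot Z_s\|_{\sigma_s}$, and its \emph{length} is the integral of the speed.
The next two lemmas are well known, cf.\ \cite[\S6]{B} and \cite{W}.

\begin{lemma}\label{lem:length}
The norm $\|\cdot\|_\sigma$ depends continuously on $\sigma$. Moreover:
\begin{enumerate}
\item If a path of length $L$ joins $\sigma$ and $\sigma'$, then $d(\sli,\sli')\le L/\pi$ and
$\|U\|_{\sigma'}\le e^L\|U\|_\sigma$ for all $U$.
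\item A path $(\sigma_s)_{0\le s<T}$ of finite length converges in $\Stab\D$ as $s\to T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma,\sigma',\epsilon$ be as in Theorem~\ref{thm:B}. If $E$ is $\sigma$-semi-stable with
$\sigma'$-HN factors $A_i$, then
\[
  \cos\pi\epsilon\sum|Z'(A_i)|\le|Z'(E)|\le(1+\sin\pi\epsilon)|Z(E)|.
\]
If $E$ is $\sigma'$-semi-stable with $\sigma$-HN factors $A_i$, then
\[
  \cos\pi\epsilon\sum|Z(A_i)|\le|Z(E)|\le|Z'(E)|+\sin\pi\epsilon\sum|Z(A_i)|.
\]
As $|U(E)|\le\sum|U(A_i)|$ in both cases, we get
\[
  \frac{\cos\pi\epsilon}{1+\sin\pi\epsilon}\,\|U\|_\sigma\le\|U\|_{\sigma'}
  \le\frac{\|U\|_\sigma}{\cos\pi\epsilon-\sin\pi\epsilon}.
\]
So, with $\delta=\|Z'-Z\|_\sigma$, both $\pi d(\sli,\sli')$ and the change in $\log\|U\|$ are at most
$\delta+O(\delta^2)$. This gives the continuity, and (1) follows by integration along the path.

For (2), choose $s_0$ such that the length $\lambda$ remaining after $s_0$ satisfies
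$\lambda e^\lambda<\sin(\pi/10)$. By (1), the curve $(Z_s)_{s\ge s_0}$ has length at most
$\lambda e^\lambda$ for the fixed norm $\|\cdot\|_{\sigma_{s_0}}$. So it stays, and converges, inside
the ball to which Theorem~\ref{thm:B} applies at $\sigma_{s_0}$. By uniqueness of path lifting,
$\sigma_s$ is the deformation given by that theorem, and therefore converges.
\end{proof}

\begin{lemma}\label{lem:open}
For a fixed object $E\neq0$, semi-stability is a closed condition on $\Stab\D$ and stability is an
open one.
\end{lemma}
\begin{proof}
The first claim follows from the continuity of $\phi^\pm_\sigma(E)$. Suppose that $E$ is
$\sigma$-stable of phase $\phi$, but is not $\sigma_j$-stable for a sequence $\sigma_j\to\sigma$.
The HN filtration or the stable factors for $\sigma_j$ give triangles $A_j\to E\to B_j$ with
$A_j,B_j\ne0$, where the phases of the $\sigma$-HN factors of $A_j$ and $B_j$ tend to $\phi$.
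Once these phases are within $1/4$ of $\phi$, each such factor has $|Z|\le\sqrt2\,|Z(E)|$.
So only finitely many classes, and finitely many phases, occur. Hence $A_j,B_j\in\sli(\phi)$ for large
$j$, which contradicts the stability of $E$.
\end{proof}

We will estimate phases along a path $(\sigma_s)_{0\le s\le T}$ by following stable objects backwards
in time. Start with a $\sigma_T$-stable object $E$, let $s$ decrease, and keep $E$ while it is stable.
Suppose that it fails to be stable at some positive time. By Lemma~\ref{lem:open} there is a largest
such time, and $E$ is semi-stable at that time. Replace $E$ by any one of its stable factors and
continue. We call the outcome a \emph{track}, and write $E_s$ for the object in hand at time $s$.

\begin{lemma}\label{lem:track}
Every track reaches $s=0$ after finitely many replacements. The object $E_s$ is $\sigma_s$-stable for
$s>0$, and $E_0$ is $\sigma_0$-semi-stable. The function $\phi(s)=\phi_{\sigma_s}(E_s)$ is continuous,
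and between replacements
\begin{equation}\label{eq:velocity}
  \dot\phi(s)=\frac1\pi\Im\frac{\dot Z_s(E_s)}{Z_s(E_s)}.
\end{equation}
\end{lemma}
\begin{proof}
By compactness and Lemma~\ref{lem:length}, there are $C,\mu>0$ such that the speed is at most $C$ and
$|Z_s|\ge\mu$ on $\sigma_s$-semi-stable objects, for all $s\in[0,T]$. As $s$ decreases, the positive
number $e^{Cs}|Z_s(E_s)|$ does not increase between replacements, and it drops by at least $\mu$ at
each replacement. So there are finitely many of them. The other claims follow from
Lemma~\ref{lem:open} and the fact that a stable factor has the phase of the object it replaces.
\end{proof}

By $(*)$, the stable factors can be chosen so as to give tracks of the following kinds.
\begin{itemize}
\item[(T1)] For $M\ne0$, there is a track with $\phi(T)=\phi^+_{\sigma_T}(M)$ and $\Hom(E_s,M)\ne0$ for
all $s$. It satisfies $\phi(0)\le\phi^+_{\sigma_0}(M)$. Dually, there is one with
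$\phi(T)=\phi^-_{\sigma_T}(M)$ and $\Hom(M,E_s)\ne0$ for all $s$, and then
$\phi(0)\ge\phi^-_{\sigma_0}(M)$.
\item[(T2)] If $A,B$ are $\sigma_T$-stable and $\Hom(A,B)\ne0$, they have tracks, constructed
simultaneously, with $\Hom(A_s,B_s)\ne0$ for all $s$. The difference
$\Delta(s)=\phi_{\sigma_s}(B_s)-\phi_{\sigma_s}(A_s)$ satisfies $\Delta(0)\le\gldim\sigma_0$.
\end{itemize}

\subsection{Hereditary categories}\

From now on $\D=\D^b(\h)$, where $\h$ is as in Theorem~\ref{thm:0}. Thus
\begin{equation}\label{eq:her}
  \Hom(\h[j],\h[k])=0\quad\text{unless}\quad k\in\{j,j+1\},
\end{equation}
and every object is a finite direct sum $\bigoplus_jM_j[j]$ with $M_j\in\h$. Let $\D_{\le k}$
(resp.\ $\D_{\ge k}$) consist of the sums over $j\le k$ (resp.\ $j\ge k$). Both are closed under
extensions and summands. A stable object $E$ is indecomposable, so it lies in a single $\h[k]$,
and we put $\deg E=k$.

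We measure the distance of $\sigma$ from $\h$ by
\[
  \rho(\sigma)=\sup_{0\ne M\in\h}\max\left\{\phi^+_\sigma(M)-\tfrac12,\ \tfrac12-\phi^-_\sigma(M)\right\}.
\]

\begin{lemma}\label{lem:rho}
The number $\rho(\sigma)$ is the supremum of $|\phi_\sigma(M)-\frac12|$ over the stable objects
$M\in\h$. We have $\rho(\sigma')\le\rho(\sigma)+d(\sli,\sli')$ and $\gldim\sigma\le2\rho(\sigma)+1$.
\end{lemma}
\begin{proof}
For $0\ne M\in\h$, choose a stable object $M'[k]$ of phase $\phi^+_\sigma(M)$, with $M'\in\h$, which
has a non-zero map to $M$. Then $k\le0$ by \eqref{eq:her}, so $\phi^+_\sigma(M)\le\phi_\sigma(M')$.
This and its dual give the first claim. The second is clear from the definition, and the third follows
from the first and \eqref{eq:her}.
\end{proof}

%=========================================================
\section{Truncated central charges: the vector field}
%=========================================================
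Fix $\sigma=(Z,\sli)\in\Stab\D$. For $t\in\RR$ put
\[
  \A_t=\sli(t,t+1],\qquad f_t=\Im(e^{-\bi\pi t}Z),\qquad \X_t=\sli(>t)\cap\D_{\le-1}.
\]
Here $\A_t$ is the heart of a bounded t-structure, $f_t\ge0$ on $\A_t$, and $\X_t$ is closed under
extensions. The central charge is recovered as $Z=2\bi\int_0^1f_t\,e^{\bi\pi t}\,dt$.
Our tangent vector will be a similar integral, in which $f_t$ is cut down to the part generated by
$\X_t$.

\subsection{A Serre subcategory of each heart}\

Let $H^0\colon\D\to\A_t$ be the cohomology functor. For $X\in\sli(>t)$ and $E\in\A_t$ we have
$\Hom(X,E)=\Hom(H^0X,E)$. The \emph{image} of a map $X\to E$ means the image of $H^0X\to E$ in $\A_t$,
and the map is \emph{onto} if its image is $E$. By the long exact cohomology sequence, a map is onto
if and only if its cocone lies in $\sli(>t)$.

\begin{definition}
Let $\Ser_t$ consist of the objects $E\in\A_t$ which admit a map $X\to E$ that is onto, with
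$X\in\X_t$. For $E\in\A_t$ put
\[
  u_t(E)=\sup\{f_t(E')\mid E'\subset E,\ E'\in\Ser_t\}\in[0,f_t(E)].
\]
\end{definition}

\begin{lemma}\label{lem:serre}\leavevmode
\begin{enumerate}
\item If $X\to E$ is onto and $X\in\X_t$, then its cocone lies in $\X_t$.
\item $\Ser_t$ is closed under finite direct sums, quotients and subobjects in $\A_t$.
\item If $E\to E_2$ is an epimorphism in $\A_t$ and $E_2\in\Ser_t$, then some subobject of $E$ which
lies in $\Ser_t$ maps onto $E_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A summand of $E$ in $\D_{\ge1}$ receives no non-zero map from $X$, by \eqref{eq:her}, and so it
vanishes. Thus $E[-1]\in\D_{\le-1}$. The cocone is an extension of $X$ by $E[-1]$, so it lies in
$\D_{\le-1}$ as well as in $\sli(>t)$.

(2) Only subobjects need an argument. Let $X\to E$ be onto with $X\in\X_t$, and let $E_1\subset E$.
By (1), the cocone $X'$ of $X\to E/E_1$ lies in $\X_t$. The sequence $H^0X'\to H^0X\to E/E_1$ is
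exact, so the image of $X'\to X\to E$ is $E_1$.

(3) Choose $X\to E_2$ onto with $X\in\X_t$. Write the kernel of $E\to E_2$ as $Y\oplus Y'$ with
$Y\in\D_{\le-1}$ and $Y'\in\D_{\ge0}$. Then $Y\in\X_t$, and $\Hom(X,Y'[1])=0$ by \eqref{eq:her}.
So the composite $X\to E_2\to(Y\oplus Y')[1]$ is given by a map $X\to Y[1]$. Complete this to a
triangle
\[
  Y\to X'\to X\to Y[1].
\]
Then $X'\in\X_t$, and $X'\to X\to E_2$ is onto because $H^0(Y[1])=0$. By construction this map lifts
to $E$. The image of a lift is the required subobject.
\end{proof}

\begin{proposition}\label{pp:add}
The function $u_t$ is additive on short exact sequences in $\A_t$. Hence it defines a linear form
$u_t\colon K_\RR\to\RR$, and $\|u_t\|_\sigma\le1$.
\end{proposition}
\begin{proof}
Let $0\to E_1\to E\to E_2\to0$ be exact. If $E'\subset E$ lies in $\Ser_t$, then so do $E'\cap E_1$
and the image of $E'$ in $E_2$. This gives $u_t(E)\le u_t(E_1)+u_t(E_2)$.

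Conversely, let $E_i'\subset E_i$ lie in $\Ser_t$ for $i=1,2$. Lemma~\ref{lem:serre}(3), applied to the
preimage of $E_2'$, gives $E'\subset E$ in $\Ser_t$ with image $E'_2$. Then $E'+E_1'\in\Ser_t$ and
$f_t(E'+E_1')\ge f_t(E_1')+f_t(E_2')$. This gives the opposite inequality.

Finally $K(\A_t)=K$, and each semi-stable object has a shift in $\A_t$, on which
$0\le u_t\le f_t\le|Z|$.
\end{proof}

\subsection{Dependence on the stability condition}\

Let $\X_t^\perp$ consist of the objects $Y$ with $\Hom(X,Y[k])=0$ for all $X\in\X_t$ and $k\in\ZZ$.
Let $L_t$ and $R_t$ be the subspaces of $K_\RR$ spanned by $\X_t$ and by $\X_t^\perp$.
As $t$ grows, $L_t$ decreases and $R_t$ increases.

\begin{lemma}\label{lem:LR}
We have $u_t=f_t$ on $L_t$ and $u_t=0$ on $R_t$. If $t<t'$, then $L_t+R_{t'}=K_\RR$.
\end{lemma}
\begin{proof}
Let $X\in\X_t$. The map $X\to H^0X$ is onto, so $u_t(H^0X)=f_t(H^0X)$. Its cocone $X'$ lies in
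$\sli(>t+1)$, and in $\X_t$ by Lemma~\ref{lem:serre}(1). Hence $X'[-1]\in\X_t$. Either $X'=0$ or
$\phi^+(X'[-1])=\phi^+(X)-1$, so induction gives $u_t(X)=f_t(X)$.

For the other two claims, note that
\begin{equation}\label{eq:vanish}
  \Hom(X,F[k])=0\quad\text{for $X\in\X_t$, $F\in\A_t\cap\D_{\ge0}$ and $k\ne0$}.
\end{equation}
This holds by \eqref{eq:her} for $k>0$, and by comparing phases for $k<0$.

Let $0\ne Y\in\X_t^\perp$, shifted so that $\phi^+(Y)\in(t,t+1]$. Let $E\to Y$ be its truncation to
$\sli(>t)$. Then $0\neq E\in\A_t$, and $\Hom(X,E)=\Hom(X,Y)=0$ for $X\in\X_t$. So $u_t(E)=0$.
A summand of $E$ in $\D_{\le-1}$ belongs to $\X_t$ and therefore vanishes. Hence $E\in\X_t^\perp$ by
\eqref{eq:vanish}. The cone of $E\to Y$ then lies in $\X_t^\perp$ and has fewer HN factors than $Y$.
By induction $u_t(Y)=0$.

For the last claim we may assume $t'<t+1$. Since $\A_t\cap\D_{\le-1}\subset\X_t$, it is enough to show
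that $[E]\in L_t+R_{t'}$ for $E\in\A_t\cap\D_{\ge0}$. Define subobjects $0=E_0\subset E_1\subset\cdots$
of $E$ as follows. If there is a non-zero map $X\to E/E_j$ with $X\in\X_{t'}$, let $E_{j+1}/E_j$ be its
image. Otherwise stop. Each $E_{j+1}/E_j$ lies in $\Ser_t$, so its class lies in $L_t$ by
Lemma~\ref{lem:serre}(1). It also lies in the torsion class $\sli(t',t+1]$ of $\A_t$, being a quotient
of $H^0X$.

We claim that the process stops. Fix $r\in(t,t')$. By the support property, there is $c>0$ with
$f_r\ge c$ on all non-zero objects of $\sli(t',t+1]$. So $f_r(E_j)\ge jc$. On the other hand, $E_j$ is
contained in the torsion part $E^+\in\sli(r,t+1]$ of $E$, and $E^+/E_j\in\sli(r,t+1]$. So
$f_r(E_j)\le f_r(E^+)$, which bounds $j$.

Let $F=E/E_j$ be the final quotient. It lies in $\D_{\ge0}$, because $E$ has no non-zero map to
$\D_{\le-1}$. By construction and \eqref{eq:vanish}, $F\in\X_{t'}^\perp$.
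Thus $[E]=[E_j]+[F]\in L_t+R_{t'}$.
\end{proof}

Let $J_\sigma\subset\RR$ be the set of points at which $t\mapsto(L_t,R_t)$ is not locally constant.
By monotonicity, it has at most $2n$ elements. For $t\notin J_\sigma$ the lemma gives
$L_t+R_t=K_\RR$. So we can choose a linear map $p_t\colon K_\RR\to L_t$ such that $1-p_t$ takes values
in $R_t$, and we take $p_t$ to be constant on each component of $\RR\setminus J_\sigma$.
When $\sigma$ varies, we indicate it by a superscript.

\begin{lemma}\label{lem:linear}
If $\sigma'=(Z',\sli')$ satisfies $d(\sli,\sli')<\on{dist}(t,J_\sigma)$, then
\[
  u_t^{\sigma'}=\Im(e^{-\bi\pi t}Z')\circ p_t^\sigma.
\]
In particular, $t\mapsto u_t^\sigma$ is continuous outside $J_\sigma$.
\end{lemma}
\begin{proof}
Choose $\eta$ with $d(\sli,\sli')<\eta<\on{dist}(t,J_\sigma)$. Then
$\X^\sigma_{t+\eta}\subset\X^{\sigma'}_t\subset\X^\sigma_{t-\eta}$. Hence
$L^\sigma_t=L^\sigma_{t+\eta}\subset L_t^{\sigma'}$ and
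$R^\sigma_t=R^\sigma_{t-\eta}\subset R_t^{\sigma'}$. Now apply Lemma~\ref{lem:LR} to $\sigma'$.
\end{proof}

\subsection{The vector field}\

Let $M\in\h$ be stable of phase $\phi$. Given $t$, let $k$ be the integer with $M[k]\in\A_t$.
If $t<\phi-1$, then $k\le-1$ and $M[k]\in\X_t$. If $t\ge\phi$, then $k\ge1$ and $M[k]$ receives no
non-zero map from $\X_t$. In the remaining range $k=0$. Therefore
\begin{equation}\label{eq:q}
  u_t(M)=q_M(t)f_t(M),\qquad\text{where}\quad
  \begin{cases}
    q_M(t)=1, & t<\phi-1,\\
    0\le q_M(t)\le1, & \phi-1\le t<\phi,\\
    q_M(t)=0, & t\ge\phi.
  \end{cases}
\end{equation}
Finitely many such $M$ span $K_\RR$. So $u_t=f_t$ for $t\ll0$ and $u_t=0$ for $t\gg0$, and the
integrand below is bounded, compactly supported and continuous outside a finite set.

\begin{definition}
Let $\one_{t<0}$ be the indicator function of the negative half-line. Put
\begin{equation}\label{eq:V}
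  V_\sigma=\frac12\overline{Z}+2\pi\int_\RR\bigl(u_t-\one_{t<0}\,f_t\bigr)\,e^{\bi\pi t}\,dt
  \ \in\ \Hom(K,\CC).
\end{equation}
We regard $V$ as a vector field on $\Stab\D$, using the central charge as a local coordinate.
\end{definition}

\begin{proposition}\label{pp:V}
Every $\sigma$-stable object $E$ satisfies
\begin{equation}\label{eq:key}
  \deg E-\phi_\sigma(E)\ \le\ \frac1\pi\Im\frac{V_\sigma(E)}{Z(E)}\ \le\ \deg E+1-\phi_\sigma(E).
\end{equation}
The function $\rho$ is finite and continuous on $\Stab\D$, and
\begin{equation}\label{eq:speed}
  \|V_\sigma\|_\sigma\le\tfrac12+2\pi\max\left\{1,\ \rho(\sigma)+\tfrac12\right\}.
\end{equation}
\end{proposition}
\begin{proof}
All three terms of \eqref{eq:key} are unchanged by shifting $E$. So let $E=M\in\h$, of phase $\phi$.
Since $f_t(M)=|Z(M)|\sin\pi(\phi-t)$, formula \eqref{eq:q} gives
\begin{equation}\label{eq:ratio}
  \frac{V_\sigma(M)}{Z(M)}=\frac{e^{-2\bi\pi\phi}}2
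  +2\pi\int_\RR\bigl(q_M(t)-\one_{t<0}\bigr)\sin\pi(\phi-t)\,e^{-\bi\pi(\phi-t)}\,dt.
\end{equation}
Write $q_M-\one_{t<0}=(\one_{t<\phi}-\one_{t<0})-(\one_{t<\phi}-q_M)$ and use
\[
  2\int_0^\phi\sin^2\pi(\phi-t)\,dt=\phi-\frac{\sin2\pi\phi}{2\pi}.
\]
The terms in $\sin2\pi\phi$ cancel, and we obtain
\[
  \frac1\pi\Im\frac{V_\sigma(M)}{Z(M)}
  =-\phi+\int_{\phi-1}^{\phi}\bigl(1-q_M(t)\bigr)\,2\sin^2\pi(\phi-t)\,dt.
\]
The last integral lies in $[0,1]$, which proves \eqref{eq:key}.

It follows that $|\phi-\frac12|\le\frac12+\|V_\sigma\|_\sigma/\pi$. The right-hand side is finite by the
support property, so $\rho$ is finite and continuous by Lemma~\ref{lem:rho}.

The integrand in \eqref{eq:ratio} has absolute value at most $1$, and it vanishes outside the interval
from $\min\{0,\phi-1\}$ to $\max\{0,\phi\}$. This interval has length
$\max\{1,|\phi-\frac12|+\frac12\}$. As $\|\cdot\|_\sigma$ can be computed on stable objects,
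\eqref{eq:speed} follows.
\end{proof}

\begin{proposition}\label{pp:osgood}
The vector field $V$ is continuous, has unique integral curves, and generates a continuous local flow.
\end{proposition}
\begin{proof}
Fix a norm $|\cdot|$ on $\Hom(K,\CC)$. Around a given point of $\Stab\D$, take a small coordinate ball
$B_{2r}$ of radius $2r$. There is a constant $C$ such that, for all $\sigma,\sigma'\in B_{2r}$,
\begin{itemize}
\item $d(\sli,\sli')\le C|Z-Z'|$, by Lemma~\ref{lem:length} applied to a straight segment;
\item $|u_t^\sigma|\le C$ for all $t$, by Proposition~\ref{pp:add} and Lemma~\ref{lem:length};
\item the integrand in \eqref{eq:V} vanishes for $|t|>C$, by \eqref{eq:q} and the continuity of $\rho$.
\end{itemize}
Let $\sigma,\sigma'\in B_r$ with $0<\delta=|Z-Z'|\le1/2$. For $t\notin J_\sigma$ put
\[
  r(t)=\min\{r,\ \on{dist}(t,J_\sigma)/C\}.
\]
On the open ball of radius $r(t)$ about $\sigma$, the form $u_t$ is an $\RR$-linear function of the
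central charge, by Lemma~\ref{lem:linear}. It is bounded by $C$ there, so this linear function has norm
at most $2C/r(t)$. Whether or not $\sigma'$ lies in that ball, we conclude that
\[
  |u_t^{\sigma'}-u_t^\sigma|\le2C\min\{1,\ \delta/r(t)\}.
\]
Since $J_\sigma$ has at most $2n$ points, the integral of the right-hand side over $[-C,C]$ is
$O(\delta\log(1/\delta))$, uniformly in $\sigma$. The other terms of \eqref{eq:V}, with the integral
restricted to $[-C,C]$, are $\RR$-linear in $Z$. Hence
\[
  |V_{\sigma'}-V_\sigma|\le C'\delta\log(1/\delta)
\]
for a constant $C'$. Peano's theorem gives the existence of integral curves. Osgood's criterion gives
their uniqueness, because $\int_0^{1/2}d\delta/(\delta\log(1/\delta))$ diverges. For a continuous vector
field, uniqueness implies continuous dependence on initial values. See \cite[Ch.~II, III and V]{H}.
\end{proof}

%=========================================================
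\section{The hereditary case: the flow}
%=========================================================

\begin{theorem}\label{thm:flow}
For each $\sigma\in\Stab\D$, the integral curve $\sigma_s=\Phi_s(\sigma)$ of $V$ starting at $\sigma$
exists for all $s\ge0$. Its speed is at most $2\pi\rho(\sigma)+7$, and
\begin{align}
  \rho(\sigma_s)-\tfrac12&\le e^{-s}\left(\rho(\sigma)-\tfrac12\right),\label{eq:rho}\\
  \gldim\sigma_s-2&\le e^{-s}\left(\gldim\sigma-2\right).\label{eq:gl}
\end{align}
\end{theorem}
\begin{proof}
Suppose that the curve exists on $[0,T]$. By \eqref{eq:velocity} and \eqref{eq:key}, every track
satisfies
\begin{equation}\label{eq:ode}
  \deg E_s-\phi(s)\le\dot\phi(s)\le\deg E_s+1-\phi(s)
\end{equation}
for all but finitely many $s$.

Let $0\ne M\in\h$ and take the first track in (T1). As $\Hom(E_s,M)\ne0$, we have $\deg E_s\le0$.
So $\dot\phi\le1-\phi$, and the continuous function $e^s(\phi(s)-1)$ does not increase. Hence
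\[
  \phi^+_{\sigma_T}(M)-1\le e^{-T}\left(\phi^+_\sigma(M)-1\right).
\]
On the dual track $\deg E_s\ge0$ and $\dot\phi\ge-\phi$, so
$\phi^-_{\sigma_T}(M)\ge e^{-T}\phi^-_\sigma(M)$. These two inequalities give \eqref{eq:rho} at time $T$.

Next let $A,B$ be $\sigma_T$-stable with $\Hom(A,B)\ne0$, and take tracks as in (T2).
By \eqref{eq:her} we have $\deg B_s\le\deg A_s+1$, so \eqref{eq:ode} gives
\[
  \dot\Delta\le\deg B_s+1-\deg A_s-\Delta\le2-\Delta.
\]
Thus $\Delta(T)-2\le e^{-T}(\Delta(0)-2)\le e^{-T}(\gldim\sigma-2)$. Taking the supremum over $A$ and
$B$ gives \eqref{eq:gl} at time $T$.

By \eqref{eq:rho}, $\rho(\sigma_s)\le\max\{\rho(\sigma),\frac12\}$ as long as the curve exists.
So \eqref{eq:speed} bounds the speed by $2\pi\rho(\sigma)+7$. If the maximal time of existence were
finite, the curve would converge by Lemma~\ref{lem:length}(2), and could then be continued.
\end{proof}

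\begin{proof}[Proof of Theorem~\ref{thm:0}(1) and (2)]
The finiteness of $\gldim$ follows from Lemma~\ref{lem:rho} and Proposition~\ref{pp:V}.
The rest of (1) is contained in Proposition~\ref{pp:osgood} and Theorem~\ref{thm:flow}.

For (2) we stop the flow at a hitting time, as in \cite{FHQWZZ}. Given $y>2$, put
\[
  T(\sigma)=\min\{s\ge0\mid\gldim\Phi_s(\sigma)\le y\},
\]
which exists by \eqref{eq:gl}. For $0\le s<T(\sigma)$ we have $\gldim\Phi_s(\sigma)>y$. For
$s>T(\sigma)$ we have $\gldim\Phi_s(\sigma)<y$, by \eqref{eq:gl} applied from time $T(\sigma)$ onwards.
These strict inequalities persist near $\sigma$, so $T$ is continuous. Hence
$(\sigma,a)\mapsto\Phi_{aT(\sigma)}(\sigma)$, for $a\in[0,1]$, is a strong deformation retraction of
$\Stab\D$ onto $\Stab_{\le y}\D$. By \eqref{eq:gl}, it preserves $\Stab_{<x}\D$ and $\Stab_{\le x}\D$
for $x>y$.

Finally, $\Stab_{<y}\D$ and $\Stab_{<x}\D$ both deformation retract onto $\Stab_{\le y'}\D$ for any
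$y'\in(2,y)$. So the inclusion of the first in the second is a homotopy equivalence.
\end{proof}

%=========================================================
\section{The finite length case: contractibility}
%=========================================================
Assume now that $\h$ has finite length, with simple objects $S_1,\dots,S_n$. Let $\ell\colon K\to\ZZ$
be the length function. Let $\sigma_\h$ be the stability condition with central charge $\bi\ell$ and
$\sli(1/2)=\h$. In the terminology of \cite{QZ} it is \emph{concentrated}, that is, its heart is a
single slice. The flow $\Phi$ brings every stability condition into the region $\rho\le3/4$, and from
there we move linearly to $\sigma_\h$.

\begin{proposition}\label{pp:linear}
Let $\sigma=(Z,\sli)$ satisfy $\rho(\sigma)\le3/4$. Then the ray $Z_s=Z+\bi s\ell$, $s\ge0$, lifts to a
path $\sigma_s$ with $\sigma_0=\sigma$. For all $s\geq 0$,
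\begin{equation}\label{eq:74}
  \gldim\sigma_s\le\max\{\gldim\sigma,\ 7/4\}.
\end{equation}
If $s>\max_j|Z(S_j)|$, then $\sli_s(0,1]=\h$.
\end{proposition}
\begin{proof}
Let $\sigma_s$ be the maximal lift. If $E=M[k]$ is $\sigma_s$-stable with $M\in\h$, then by
\eqref{eq:velocity} its phase moves with velocity
\begin{equation}\label{eq:cos}
  \frac{\ell(M)}{\pi|Z_s(M)|}\cos\pi\phi_{\sigma_s}(M).
\end{equation}
This is positive when $\phi_{\sigma_s}(M)\in(-\frac12,\frac12)$, and negative when
$\phi_{\sigma_s}(M)\in(\frac12,\frac32)$.

\textbf{Step I.} We show that $\rho(\sigma_s)\le3/4$ throughout. By continuity, it is enough to prove
this at a time $T$ such that $\rho<1$ on $[0,T]$. Take the first track in (T1) for a non-zero object of
$\h$, and write $E_s=M[k]$ with $M\in\h$ and $k\le0$. Whenever $\phi(s)>5/4$, we have
$\phi_{\sigma_s}(M)\in(\frac54,\frac32)$, and so $\dot\phi(s)<0$. Since $\phi(0)\le5/4$, we get
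$\phi(T)\le5/4$. The dual track gives the lower bound $-1/4$.

\textbf{Step II.} We show that the lift exists for all time. Put $N(z)=\max\{|\Re z|,|\Im z|\}$, and
along a track on $[0,T]$ consider the ratio
\[
  \kappa(s)=|\ell(E_s)|\big/N(Z_s(E_s)).
\]
Between replacements, $E_s=M[k]$ is fixed and $z=Z_s(M)$ moves vertically upwards. By Step~I we have
$\Im z\ge-|\Re z|$, so $N(z)=\max\{|\Re z|,\Im z\}$ does not decrease with $s$. At a replacement,
$N\circ Z_s$ is additive over the stable factors and $|\ell|$ is subadditive. So we can choose a factor
whose ratio is at least that of the object it replaces. For such a track $\kappa(T)\le\kappa(0)$, whence
\[
  \frac{|\ell(E_T)|}{|Z_T(E_T)|}\le\kappa(T)\le\kappa(0)\le\sqrt2\,\|\ell\|_\sigma.
\]
As $E_T$ is an arbitrary $\sigma_T$-stable object, the speed is bounded, and
Lemma~\ref{lem:length}(2) applies.

\textbf{Step III.} Take tracks as in (T2), and write $A_s=M[j]$ and $B_s=M'[k]$ with $M,M'\in\h$.
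Suppose that $\Delta(s)>7/4$. Since $k\le j+1$, we have $\phi_{\sigma_s}(M')-\phi_{\sigma_s}(M)>3/4$.
Both phases lie in $[-\frac14,\frac54]$, so $\phi_{\sigma_s}(M)<\frac12<\phi_{\sigma_s}(M')$.
Then $\dot\Delta(s)<0$ by \eqref{eq:cos}. Hence $\Delta(T)\le\max\{\Delta(0),7/4\}$, which proves
\eqref{eq:74}.

Finally, if $s>\max_j|Z(S_j)|$, then $\Im Z_s>0$ on all non-zero objects of $\h$. By Step~I, every
stable object in $\h[k]$ then has phase in $(k,k+1)$. So $\sli_s(0,1]\subset\h$, and nested hearts of
bounded t-structures coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:0}(3)]
The function $T(\sigma)=\log\max\{1,\,4\rho(\sigma)-2\}$ is continuous. By \eqref{eq:rho}, the homotopy
$(\sigma,a)\mapsto\Phi_{aT(\sigma)}(\sigma)$, $a\in[0,1]$, moves $\Stab\D$ into the region
$\rho\le3/4$. By \eqref{eq:gl}, it preserves $\Stab_{<x}\D$ and $\Stab_{\le x}\D$ for every $x\ge2$.

Let $\rho(\sigma)\le3/4$ and $0\le a<1$. Take $\sigma_s$ from Proposition~\ref{pp:linear} with
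$s=a/(1-a)$, and multiply its central charge by $1-a$. This gives a stability condition $\Psi_a(\sigma)$
with central charge
\[
  (1-a)Z+a\,\bi\ell.
\]
It depends continuously on $(\sigma,a)$, since $\sigma_s$ is the flow of the constant vector field
$\bi\ell$. For $a$ close to $1$, locally uniformly in $\sigma$, its heart is $\h$. Small deformations of
$\sigma_\h$ also have heart $\h$, and a stability condition is determined by its heart and central
charge. So for such $a$, $\Psi_a(\sigma)$ is the deformation of $\sigma_\h$ given by
Theorem~\ref{thm:B}. Thus $\Psi$ extends continuously by $\Psi_1(\sigma)=\sigma_\h$.

By \eqref{eq:74} and $\gldim\sigma_\h\le1$, the homotopy $\Psi$ also preserves the conditions
$\gldim<x$ and $\gldim\le x$ for $x\ge2$. The concatenation of the two homotopies is the required
contraction.
\end{proof}

%=========================================================
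\section{The quiver case: Euclidean and wild types}
%=========================================================
In this section $Q$ is a connected acyclic quiver, $\h=\on{mod}\CC Q$, and $\tau$ is the
Auslander--Reiten translation of $\D=\D^b(\h)$.

\subsection{Total semi-stability}\

We use two classical facts about a wild quiver $Q$.
\begin{itemize}
\item If $X$ and $Y$ are non-zero regular modules, then $\Hom(X,\tau^mY)\ne0$ for $m\gg0$ (\cite{Ba}).
\item The vectors with positive entries whose symmetrized Euler product with every simple is negative
form a non-empty open cone in $K_\RR$, and each lattice point of this cone is the class of an
indecomposable module (\cite{K}).
\end{itemize}
The modules in the second fact have negative Tits form, so they are regular. Hence the classes of
regular modules span $K_\RR$.

\begin{proposition}\label{pp:wild}
Let $Q$ be wild. Every $\sigma\in\ToSS\D$ is concentrated and has $\gldim\sigma=1$.
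The space $\ToSS\D$ has infinitely many connected components.
\end{proposition}
\begin{proof}
Let $X,Y$ be indecomposable regular modules. From $\Hom(Y,\tau Y[1])\ne0$ and $\gldim\sigma\le1$ we get
$\phi_\sigma(\tau Y)\le\phi_\sigma(Y)$. So for $m\gg0$,
\[
  \phi_\sigma(X)\le\phi_\sigma(\tau^mY)\le\phi_\sigma(Y).
\]
By symmetry, all indecomposable regular modules have the same phase $\psi(\sigma)$. The pair
$Y,\tau Y[1]$ then shows that $\gldim\sigma=1$. Since the regular modules span $K_\RR$, the central
charge takes values in $\RR e^{\bi\pi\psi(\sigma)}$. So all phases lie in $\psi(\sigma)+\ZZ$, and
$\sigma$ is concentrated.

For an indecomposable object $E$, the function $\phi_\sigma(E)-\psi(\sigma)$ on $\ToSS\D$ is continuous
and integer valued, hence constant on components. Take $E=\tau^{-j}P$, where $P$ is an indecomposable
projective module and $j\ge0$. At the point $\tau^{-m}\sigma_\h\in\ToSS\D$, this function equals the
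degree of $\tau^{m-j}P$, which is $0$ for $m\le j$ and $-1$ for $m>j$. So the points
$\tau^{-m}\sigma_\h$, $m\ge0$, lie in distinct components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:0}]
For $N\ge2$ apply Theorem~\ref{thm:0}(3). For $N=1$ the space is $\ToSS\D$. It is contractible for
Euclidean $Q$ by \cite[Thm.~1.1 and \S\S4--6]{QZ}, and Proposition~\ref{pp:wild} covers wild $Q$.
\end{proof}

For wild $Q$, the minimum of $\gldim$ is thus attained on a disconnected set, while $\Stab_{<x}\D$ is
contractible for $x\ge2$. This is the failure of (C2) announced in the introduction.

\subsection{The constant two}\

Every $\sigma$ with heart $\h$ has $\rho(\sigma)\le1/2$ and $\gldim\sigma\le2$. Suppose that some
semiflow obeys the speed bound of Theorem~\ref{thm:flow} and satisfies \eqref{eq:main} with a constant
$c<2$ in place of $2$. Following it for unit time would join every such $\sigma$ to
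$\Stab_{\le x}\D$, where $x=c+(2-c)/e<2$, by a path of length at most $\pi+7$.
The next result shows that this is impossible in general.

\begin{proposition}\label{pp:sharp}
Let $Q$ be the Kronecker quiver with three arrows. For any $L>0$ and $x<2$, there is a stability
condition $\sigma$ with heart $\h$ such that no path of length at most $L$ joins $\sigma$ to
$\Stab_{\le x}\D$.
\end{proposition}
\begin{proof}
Write dimension vectors as $(a,b)$, with $a$ at the source. For $0<\epsilon\le e^{-2L}/4$, let $\sigma$
have heart $\h$ and central charge $Z(a,b)=(b-a)+\bi\epsilon(a+b)$. The indecomposable preprojective
and preinjective modules of the Kronecker quiver with two arrows, extended by zero on the third arrow,
are $\sigma$-stable. They have dimension vectors $(k,k+1)$ and $(k+1,k)$, and central charges
$\pm1+\bi\epsilon(2k+1)$, for $k\ge0$. Taking shifts into account, every unit vector of $\CC$ is within
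distance $\epsilon$ of the set
\[
  \Sigma=\{Z(E)/|Z(E)|\mid E\text{ is $\sigma$-semi-stable}\}.
\]
Let $A$ and $B$ be the modules above of dimension vectors $(3,4)$ and $(4,3)$. Their Euler product is
$\chi(A,B)=12+12-27<0$, so $\Hom(A,B[1])\ne0$.

Consider a path $\sigma_s$ of length at most $L$ starting at $\sigma$. Write $Z_s=g_s\circ Z$ with
$g_s\in\on{End}_\RR(\CC)$. As long as $g_s$ remains invertible, uniqueness of path lifting shows that
$\sigma_s$ lies in the $\widetilde{\on{GL}}{}_2^+(\RR)$-orbit of $\sigma$, and so has the same
semi-stable objects. By Lemma~\ref{lem:length}(1), both $\|Z_s\|_\sigma$ and $\|Z\|_{\sigma_s}$ are at
most $e^L$. That is, $e^{-L}\le|g_sv|\le e^L$ for $v\in\Sigma$. By the choice of $\epsilon$, it follows
that
\[
  e^{-L}/2\le|g_sv|\le2e^L\qquad\text{for all unit vectors $v$}.
\]
By continuity, $g_s$ therefore stays along the whole path in a compact subset of $\on{GL}_2^+(\RR)$
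which depends only on $L$.

As $\epsilon\to0$, the angle between $Z(A)=1+7\bi\epsilon$ and $-Z(B)=1-7\bi\epsilon$ tends to zero.
So does the angle between their images under $g_s$, uniformly over all such paths. Since
$0<\phi_{\sigma_s}(B)-\phi_{\sigma_s}(A)<1$, this difference tends uniformly to $1$.
For small $\epsilon$ we conclude that
\[
  \gldim\sigma_s\ge1+\phi_{\sigma_s}(B)-\phi_{\sigma_s}(A)>x.\qedhere
\]
\end{proof}

This restricts the speed of a contraction below level $2$. It does not decide whether one exists.

%=========================================================
\end{document}
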